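\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\O{{\mathcal O}}
\def\A{{\mathcal A}}
\def\H{{\mathcal H}}
\def\L{{\mathcal L}}
\def\N{{\mathcal N}}
\def\Q{{\mathcal Q}}
\def\T{{\mathcal T}}
\def\Y{{\mathcal Y}}
\def\PP{{\mathcal P}}
\def\ZZ{{\mathcal Z}}
\def\tC{{\tilde C}}
\def\t{\theta}
\def\s{\sigma}
\def\e{\varepsilon}
\def\de{\delta}
\def\a{\alpha}
\def\ee{{\bf e}}
\def\tch#1#2{{\t\left[\begin{matrix}{#1}\\ {#2}\end{matrix}\right]}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Theta-null equations for the locus of ramified Pryms}
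\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Mumford characterized hyperelliptic Jacobians by the vanishing of theta constants. We extend this characterization from double covers of $\P^1$ to double covers of curves of arbitrary genus with at least eight branch points. We give an explicit set of theta constants that define the locus of their Prym varieties, as a scheme, near the period matrix of every smooth cover.

We then prove the converse: if these theta constants vanish and the abelian variety has no exceptional Hodge classes of degree at most six, then it is the Prym variety of a possibly nodal cover. This solves the Schottky problem for these Pryms outside the Hodge loci, where additional components do occur.
\end{abstract}
\maketitle

\section{Definitions and notations}
The ground field is $\C$. We fix integers $k\ge3$ and $h\ge0$, and put $g:=k+h$ and $r:=k+1$. For $\tau$ in the Siegel space $\H_g$ and $\e,\de\in\{0,1\}^g$ let
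$$
\tch\e\de(\tau,z):=\sum_{n\in\Z^g+\e/2}\ee\big(n\cdot\tau n+2n\cdot(z+\de/2)\big),\qquad \ee(t):=\exp(\pi it).
$$
A characteristic $m=[\e;\de]\in\F_2^{2k}$ of genus $k$ has parity $e(m):=(-1)^{\e\cdot\de}$. We extend it to genus $g$ in $2^h$ ways:
$$
\t_{m,\rho}(z):=\tch{\e\ \ 0}{\de\ \ \rho}(\tau,z),\qquad\rho\in\F_2^h.
$$

Let $\Lambda:=\tau(\Z^k\oplus2\Z^h)+\Z^g$. The standard symplectic form $\langle\ ,\ \rangle$ defines on $P=P_\tau:=\C^g/\Lambda$ a polarization $\Xi$ of type $(1,\ldots,1,2,\ldots,2)$, with $h$ twos. Every point of the moduli space $\A$ of abelian varieties of this type arises in this way. The dual lattice satisfies $2\Lambda^\vee\subset\Lambda$. Reducing the first $k$ entries of $a$ and $b$ modulo 2 sends $\lambda=\tau a+b$ to a characteristic $\bar\lambda$, and identifies $\Lambda/2\Lambda^\vee$ with $\F_2^{2k}$.

For fixed $m$ the functions $\t_{m,\rho}$ are a basis of sections of a symmetric line bundle $\Xi_m$ on $P$, whose semicharacter is $\lambda\mapsto e(m+\bar\lambda)e(m)$. The $\Xi_m$ are exactly the symmetric line bundles representing the polarization whose semicharacter is trivial on $2\Lambda^\vee$. We also write $\Xi$ for $\Xi_0$. We denote by $\varphi:P\to\hat P$ the polarization isogeny, which has degree $4^h$ and kernel $K(\Xi)=\Lambda^\vee/\Lambda$.

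Fix $\eta_1,\ldots,\eta_{2k+1}\in\F_2^{2k}$ with $\langle\eta_i,\eta_j\rangle=1$ for $i\ne j$, for example the characteristics of the Weierstrass points in \cite[section 5]{gr}. Any $2k$ of them form a basis and their sum is zero, so two such systems differ by a change of symplectic basis of $\Lambda$. There is a unique $\kappa$ such that all $\kappa+\eta_i$ have the same parity. Writing $\eta_S:=\sum_{i\in S}\eta_i$, the equations we study are
\begin{equation}\label{van}
\t_{\kappa+\eta_S,\,\rho}(0)=0\qquad\text{for all $S$ with $|S|<k$ and all $\rho\in\F_2^h$}.
\end{equation}
They say that the origin is a base point of each $\Xi_{\kappa+\eta_S}$ with $|S|<k$. Theta constants are modular forms on a finite cover of $\A$, so the solutions of (\ref{van}) project to a closed subvariety $\ZZ\subset\A$.

The Prym variety of a double cover of a smooth genus $h$ curve with $2r$ branch points is a point of $\A$. Let $\PP\subset\A$ be the closure of the set of these points. It is irreducible of dimension $3h-3+2r$, and describing it is the Schottky problem for ramified Pryms. By a {\it nodal cover} we mean an integral curve with at most nodes, with an involution that fixes each node and preserves its two branches. Its Prym variety is the identity component of the anti-invariant part of $\Pic^0$, polarized by the theta divisor of the normalization. As in \cite{be1}, this is an abelian variety, and it deforms along with a smoothing of the cover. It thus lies in $\PP$ if there are $2r$ smooth fixed points and the quotient has arithmetic genus $h$.

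We call $P$ {\it Hodge general} if for $j=1,2,3$ all rational Hodge classes in $H^{2j}(P)$ are multiples of $\Xi^j$. This holds outside a countable union of proper special subvarieties of $\A$. For odd $g$ it holds whenever $\operatorname{End}(P)=\Z$, by \cite{ri}.

\smallskip
We first show that (\ref{van}) are local equations for the Prym locus at every smooth cover (theorem \ref{local}). Our main result, theorem \ref{main}, is global: {\it a Hodge general abelian variety lies in $\PP$ if and only if it has a period matrix satisfying (\ref{van})}. No non-vanishing or general position condition is imposed.

For $h=0$ the equations (\ref{van}) are those of Mumford \cite[theorem 9.1]{mu2}, and Poor \cite{po} proved that on irreducible abelian varieties they define exactly the hyperelliptic locus. Grushevsky \cite{gr} described this locus by cubic identities expressing a family of multisecants of the Kummer variety, and Fiorentino and Salvati Manni \cite{fs} related the two descriptions. Pryms of covers with two or no branch points were characterized by Krichever \cite{kr} and by Grushevsky and Krichever \cite{gk}, through identities involving auxiliary parameters. For six or more branch points Naranjo and Ortega \cite{no} proved that the Prym map is an embedding. We do not know of an earlier description of its image by theta constants for $h>0$.

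The proof starts, as in \cite{gr}, from a family of multisecants. For $h>0$ these are not secants of a Kummer variety, and the trisecant criterion is not available. We instead assemble them into a sheaf $G$ on $P$, and find the curve as the set of $\xi\in\hat P$ for which $G\otimes\xi$ has a section. The main difficulty is to show that this set is not finite, which is done in sections \ref{restr} and \ref{count}.

\section{Theta constants of Prym varieties}\label{prym}
Let $\pi:\tC\to C$ be a double cover of a smooth genus $h$ curve, with involution $\iota$, ramified at $p_0,\ldots,p_{2k+1}$. Put $b_i:=\pi(p_i)$, and write $\pi_*\O=\O\oplus D^{-1}$, so that $\deg D=r$. We recall from \cite{mu1} that the Prym variety $P$ has lattice $\Lambda=H_1(\tC,\Z)^-$, that $\pi^*$ is injective, and that $K(\Xi)=\pi^*J(C)[2]$. Moreover $K_\tC=\pi^*(K_CD)$, and the cotangent space of $P$ is $H^0(K_CD)$.

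For a path $a$ from $p_i$ to $p_j$ let $c_{ij}:=a-\iota a\in\Lambda$. Away from the ramification points, the intersections of two such cycles come in pairs, so
\begin{equation}\label{cij}
\langle c_{ij},c_{i'j'}\rangle\equiv|\{i,j\}\cap\{i',j'\}|\pmod 2 .
\end{equation}
We can therefore choose a period matrix $\tau$ of $P$ for which $\bar c_{0i}=\eta_i$.

\begin{thm}\label{local}
This period matrix satisfies (\ref{van}). Near $\tau$ the subscheme of $\H_g$ defined by (\ref{van}) is smooth of dimension $3h-3+2r$, and consists of the Prym period matrices of the nearby covers.
\end{thm}
The first statement is a matter of labeling the invariant theta characteristics studied by Beauville \cite{be2}; see also the description of the base locus of $|\Xi|$ in \cite{no}.
\begin{proof}
For $T\subset\{0,\ldots,2k+1\}$ with $|T|\equiv r \pmod 2$ put $p_T:=\sum_{i\in T}p_i$, and define $b_T$ similarly. Choose $M$ with $M^2=K_CD(-b_T)$. Then $\vartheta:=\pi^*M(p_T)$ is a theta characteristic, which we call of type $T$. We have $\pi_*\vartheta=M\oplus K_CM^{-1}$, so
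\begin{equation}\label{par}
h^0(\vartheta)\equiv\chi(M)=(r-|T|)/2\pmod2 .
\end{equation}
The symmetric theta divisor $\Theta_\vartheta\subset J(\tC)$ has semicharacter $\lambda\mapsto(-1)^{h^0(\vartheta+\lambda/2)+h^0(\vartheta)}$. By (\ref{par}) it is trivial on $2\Lambda^\vee$. Thus $\O(\Theta_\vartheta)|_P=\Xi_{m(T)}$ for some $m(T)$. This does not depend on $M$, since translations by $\pi^*J(C)$ do not change the restriction.

Modulo $\pi^*J(C)$ the point $c_{0i}/2$ equals $p_i-p_0$. Hence $\vartheta+c_{0i}/2$ has type $T\triangle\{0,i\}$, and $m(T\triangle\{0,i\})=m(T)+\eta_i$. Let $T_0$ be $\emptyset$ or $\{0\}$, according to the parity of $r$. By (\ref{par}) all $m(T_0)+\eta_i$ have the same parity. So $m(T_0)=\kappa$, and $m(T)=\kappa+\eta_{T\setminus\{0\}}$ for all $T$.

If $|T\setminus\{0\}|<k$, then $\chi(M)>0$, and every translate of $\Theta_\vartheta$ by $\pi^*J(C)$ contains the origin. The restrictions of the equations of these translates span a non-zero subspace of $H^0(\Xi_{m(T)})$. It is invariant under the theta group, because $K(\Xi)\subset\pi^*J(C)$, so it is the whole space. This proves (\ref{van}).

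\smallskip
For a line bundle $A$ on $C$ let $I_2(A):=\ker(S^2H^0(A)\to H^0(A^2))$. The codifferential of the Prym map is this multiplication map for $A=K_CD$, and it is surjective \cite[section 2]{no}. So the nearby Prym period matrices form a smooth germ of the stated dimension, with conormal space $I_2(K_CD)$. By the heat equation, it remains to show that $I_2(K_CD)$ is spanned by the Hessians at the origin of the sections of the bundles $\Xi_{m(T)}$ with $|T|=r-4$.

We have $I_2(A)=H^0(C^{(2)},\N_A)$, where $\N_A$ is the descent of $A\boxtimes A$ to the symmetric square, twisted by the ideal of the diagonal. Restriction to the diagonal shows that $H^2(\N_A)=0$ for $\deg A\ge2h$ and, by normal generation, that $H^1(\N_A)=0$ for $\deg A\ge2h+1$. Three distinct curves $b+C\subset C^{(2)}$ have no common point. Their Koszul complex thus shows that for $\deg A\ge2h+3$ the three subspaces $I_2(A(-b))$ span $I_2(A)$. By induction, $I_2(K_CD)$ is spanned by the subspaces $I_2(M^2)$ with $|T|=r-4$, that is with $\deg M=h+1$.

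For such an $M$ and general $c\in J(C)$, take bases $s_0,s_1$ of $H^0(Mc)$ and $t_0,t_1$ of $H^0(Mc^{-1})$. They are also bases of $H^0(\vartheta\otimes\pi^*c^{\pm1})$. By the Riemann--Kempf theorem the quadric $\det(s_it_j)\in I_2(M^2)$ is one of our Hessians. On $C\times C$ it factors as $(s_0\wedge s_1)(t_0\wedge t_1)$. So its divisor on $C^{(2)}$ is the pullback of $\Theta_c+\Theta_{-c}$ under the map $p+q\mapsto M(-p-q)\in\Pic^{h-1}(C)$. The divisors $\Theta_c+\Theta_{-c}$ span $|2\Theta|$. Finally, every translate of $|2\Theta|$ pulls back to a complete linear system on $C^{(2)}$. For $h\le2$ this holds because the Abel map is onto with connected fibers. For $h\ge3$ it holds because $W_2$ is normal and $H^1(I_{W_2}(2\Theta)\otimes\xi)=0$ for all $\xi\in\Pic^0$, see \cite[section 4]{pp}.
\end{proof}

\section{Pure spinors and multisecants}
Consider the vector $x(z)\in\C^{2^k}$ with components
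$$
x_\s(z):=\tch{\s\ \ 0}{0\ \ 0}(2\tau,z),\qquad\s\in\F_2^k .
$$
They are even and linearly independent, and for $h=0$ the map $z\mapsto x(2z)$ is the Kummer map. For $m=[\e;\de]$ put $(\gamma_mx)_\s:=(-1)^{\s\cdot\de}x_{\s+\e}$ and $Q_m(x,y):=(\gamma_mx)\cdot y$. Summing Riemann's bilinear addition theorem over $\rho$ gives
\begin{equation}\label{bil}
\sum_\rho\t_{m,\rho}(0)\,\t_{m,\rho}(z)=2^h\,Q_m(x(z),x(z)).
\end{equation}
For $\lambda=\tau a+b\in\Lambda$ we have
$$
x(z+\lambda)=\ee(-a\cdot\tau a/2-a\cdot z)\,\gamma_{\bar\lambda}\,x(z).
$$
Thus $x$ is a section of a vector bundle $E$ on $P$, namely the direct image of the principal theta bundle of $\C^g/(2\tau\Z^g+\Z^g)$. In particular $h^0(E\otimes\xi)=1$ for all $\xi\in\hat P$. We write $n_P$ for multiplication by $n$. For even $n$ the bundle $n_P^*E$ is a sum of $2^k$ copies of a line bundle of class $n^2\Xi/2$.

Let $\gamma_i$ be a scalar multiple of $\gamma_{\eta_i}$ with $\gamma_i^2=1$. These $2k+1$ operators anticommute, and make $\C^{2^k}$ the spin representation of ${\rm Spin}(2k+1)$. The form $Q_m$ is symmetric or skew according to the parity of $m$. Hence $Q_\kappa(\gamma_ix,y)=\pm Q_\kappa(x,\gamma_iy)$ with a sign independent of $i$, and $Q_\kappa$ is the invariant bilinear form.

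\begin{fact}[Cartan, see \cite{ch}]
A spinor $x\ne0$ is pure, i.e. annihilated by a $k$-dimensional space of linear combinations of the $\gamma_i$, if and only if $Q_\kappa(\prod_{i\in S}\gamma_ix,x)=0$ for all $|S|<k$. A pure spinor is determined up to scale by its annihilator.
\end{fact}

By (\ref{bil}), the equations (\ref{van}) say exactly that every non-zero $x(z)$ is pure. For hyperelliptic Jacobians this link with spinors goes back to van Geemen \cite{vg}.

Put $\gamma_0:=\sqrt{-1}\cdot{\rm Id}$. For a pure $x$ let
$$
U_x:=\Big\{v\in\C^{2r}:\ \sum_{i=0}^{2k+1}v_i\gamma_ix=0\Big\}.
$$
By the Clifford relations $U_x$ is isotropic for $\sum v_i^2$. It has dimension $r$, since a unit vector of $\C^{2k+1}$ orthogonal to the annihilator of $x$ preserves the line $\C x$. The $U_x$ form the tautological bundle of the spinor variety, whose determinant is $\O(-2)$. Geometrically, the $2r$ points $\gamma_ix(z)$ span only a $\P^k$, for every $z$. These are our multisecants.

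\smallskip
{\it From now until the end of section \ref{count} we assume that $\tau$ satisfies (\ref{van}) and that $P$ is Hodge general.} Since $k\ge3$, the classes $\Xi^j/j!$ for $j\le3$ are integral and indivisible. So every integral Hodge class of degree $2j\le6$ is an integer multiple of $\Xi^j/j!$.

Let $\xi_i$ be the line bundle given by the character $(-1)^{\langle\eta_i,\bar\lambda\rangle}$, let $\xi_0=\O$, and put $W:=\bigoplus\xi_i$. Then $v\mapsto\sum v_i\gamma_ix$ is a map $W\to E$. Let $U$ be its kernel, and let $G\subset E$ be the saturation of its image. The sheaf $G$ is reflexive, and it is symmetric because $x$ is even. Outside the zero locus $B\subset P$ of $x$ we have an exact sequence of vector bundles
\begin{equation}\label{lag}
0\to U\to W\to G\to0,\qquad G\cong U^\vee .
\end{equation}

\begin{prop}\label{chern}
The locus $B$ has codimension at least 4, and
$$
\ch_0G=r,\quad\ch_1G=\Xi,\quad\ch_2G=0,\quad\ch_3G=c\,\Xi^3/6\quad\text{with }c\ge0 .
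$$
\end{prop}
\begin{proof}
Suppose that $B$ has codimension $j\le3$, and let $Z$ be a component of this codimension. The class of $2_P^{-1}(Z)$ is a positive integer multiple of $4^j\Xi^j/j!$. On the other hand $2_P^{-1}(B)$ is the base locus of a linear system of class $2\Xi$, and $j$ general members of this system meet properly. Comparing degrees gives $4^j/j!\le2^j$, which is false for $j=1,2,3$.

We can thus compute on a complete intersection threefold avoiding $B$. The formula for the determinant of the tautological bundle gives $2_P^*\ch_1G=4\Xi$, and (\ref{lag}) gives $\ch_2G=0$. Chern characters on a torus are integral, so $c\in\Z$. On the threefold $G$ is nef, being a quotient of $W$, and $c_3(G)=(1+2c)\Xi^3/6$. Hence $1+2c\ge0$, and so $c\ge0$.
\end{proof}

\begin{rem}
For $k=2$ every spinor is pure, so (\ref{lag}) exists on every abelian variety of type $(1,1,2,\ldots,2)$. The multisecants alone therefore cannot produce a curve. It is proposition \ref{chern} that singles out $k\ge3$.
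\end{rem}

\section{Restriction to surfaces of small degree}\label{restr}
For a large even $n$ put $G_n:=n_P^*G$ and $H:=\Xi^n$. Then $c_1(G_n)=nH$, and $n_P^*W$ is trivial.

\begin{prop}\label{GM}
Fix $\a>0$. If $n$ is even and large enough, and $Y$ is a general intersection of $g-2$ divisors in $|H|$, then $H^0(Y,G_n\otimes H^m)=0$ for all $m\le-\a n$.
\end{prop}

The proof adapts the Grauert--M\"ulich argument \cite[chapter 3]{hl} to Bridgeland stability. The idea of combining stability with multiplication by large $n$ comes from \cite{bms}.

Let $\omega$ be an ample class on a smooth projective surface. For $w=\beta+i\a$ with $\a>0$ put $Z_w(F):=-\int e^{-w\omega}\ch(F)$. Let ${\rm Coh}^\beta$ be the category of complexes in degrees $-1,0$ such that $H^{-1}$ is torsion-free with all slopes $\le\beta$, and $H^0$ has all slopes $>\beta$. Here the slope is $\omega\ch_1/\omega^2\ch_0$.

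\begin{fact}[see \cite{ms}, section 6]\label{stab}
The pairs $\s_w=(Z_w,{\rm Coh}^\beta)$ form a continuous family of stability conditions with the support property. Semistable objects satisfy $(\omega\ch_1)^2\ge2\omega^2\ch_0\ch_2$. A line bundle of class $y\omega$ with $y>\beta$ is stable.
\end{fact}

The inequality says that for a semistable $F$ the polynomial $w\mapsto Z_w(F)$, of degree at most two, has only real roots. So $|\partial_wZ_w(F)|\le2|Z_w(F)|/\a$. By Bridgeland's deformation theorem \cite[theorem 7.1]{br}, a relative change of the central charge of size less than $\sin\pi\epsilon$, for small $\epsilon$, moves the extreme phases of every object by less than $\epsilon$. Applying this locally along a horizontal segment, we see that the extreme phases are Lipschitz in $\beta$ with constant $1/\a$. Equivalently:
\begin{equation}\label{lip}
\begin{array}{c}
\text{twisting by a line bundle of class $t\omega$ changes the largest}\\
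\text{and the smallest phase of any object by at most $|t|/\a$.}
\end{array}
\end{equation}
This bound does not depend on the surface. We also need the Grothendieck--Lefschetz theorem.

\begin{fact}[\cite{ha}, chapter IV, section 1]\label{leff}
Let $Y$ be a complete intersection of dimension at least two in a smooth projective variety. Vector bundles on the formal completion along $Y$, and maps between them, extend to a Zariski neighborhood of $Y$.
\end{fact}

\begin{proof}[Proof of proposition \ref{GM}]
Let $S:=H^0(H)^{\oplus(g-2)}$, and let $\Y\subset P\times S$ be the universal intersection. The projection $p:\Y\to P$ is the vector bundle $M_H^{\oplus(g-2)}$, where $M_H:=\ker(H^0(H)\otimes\O\to H)$. Its relative tangent bundle is $\T=p^*M_H^{\oplus(g-2)}$. By semicontinuity we may take for $Y$ the generic fiber of $\Y\to S$. This is a smooth surface over $\K:=\C(S)$, and it avoids $n_P^{-1}(B)$. Put $G_Y:=G_n|_Y$. We use the stability condition $\s_{i\a}$ on $Y_{\bar\K}$, with $\omega=nH=n^2\Xi$.

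\smallskip
{\it Step 1: the Harder--Narasimhan filtration of $G_Y$ has at most $n$ factors.}
The bundle $G_Y$ is globally generated. A torsion-free quotient of degree $\le0$ would thus give a non-zero map $G_Y\to\O$, and by (\ref{lag}) a constant vector $v\ne0$ with $\sum v_i\gamma_ix(nz)=0$ on $Y$. The $\gamma_i$ are linearly independent. So are the restrictions to $Y$ of the $x_\s(nz)$, because for large $n$ a general intersection passes through $2^k$ general points of $P$. Hence there is no such $v$, and $G_Y\in{\rm Coh}^0$.

Let $0=F_0\subset F_1\subset\dots\subset F_l=G_Y$ be its filtration in ${\rm Coh}^0$, with phases $\phi_1>\dots>\phi_l$. Each $F_i$ is a torsion-free sheaf, although the map of sheaves $F_i\to G_Y$ need not be injective. The sheaf $F_1$ has positive degree, so $\phi_1<1$, and all the factors have positive degree.

The pairs $F_i\to G_Y$ are unique up to a unique isomorphism, so they are defined over $\K$. The line bundle $\det F_i$ extends to $\Y$, and so comes from a line bundle $D_i$ on $P$, which is unique by the Lefschetz theorem. For $\zeta\in P[n]$ we have $t_\zeta^*H\cong H$, so the translation $t_\zeta$ lifts to an automorphism of $\Y$ covering a linear automorphism of $S$. This lift preserves $G_n$ and $\omega$, and hence the filtration. Thus $D_i$ is invariant under $P[n]$. As $NS(P)=\Z\Xi$ and $\Xi$ is indivisible, the class of $D_i$ is $d_iH$ with $d_i\in\Z$. We have $0<d_1<\dots<d_l=n$, and so $l\le n$.

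\smallskip
Put $a:=3g+3$. In the next two steps we prove that
\begin{equation}\label{gap}
\phi_i-\phi_{i+1}\le\frac{2a}{\a n^2}\qquad\text{for }0<i<l .
\end{equation}
Suppose that this fails for some $i$. Let $F:=F_i$, let $f:F\to G_Y$ be the map, $N$ its kernel as a map of sheaves, and $\Q$ its cone. The bundle $\Xi^{-j}$ has class $-j\omega/n^2$, and $N=H^{-1}(\Q)$. So (\ref{lip}) gives
\begin{equation}\label{homs}
\Hom(F\otimes\Xi^{-j},\Q)=\Hom(F\otimes\Xi^{-j},N)=0\qquad\text{for }0\le j\le2a .
\end{equation}
The sheaf $F$ is locally free. Indeed $f$ extends to $F^{\vee\vee}$, and $F^{\vee\vee}/F$, having phase one, has no maps to $\Q$. Thus the extension factors through $F$, which makes $F$ a direct summand of $F^{\vee\vee}$.

\smallskip
{\it Step 2: $F$ has a flat connection along the fibers of $p$.}
For $j\ge3$ the multiplication map $H^0(H)\otimes H^0(\Xi^j)\to H^0(H\otimes\Xi^j)$ is onto \cite[section 7.3]{bl}, so $M_H\otimes\Xi^j$ has no higher cohomology. Thus $M_H$ is $(g+1)$-regular with respect to $\Xi^3$, and the kernel of the surjection $H^0(M_H\otimes\Xi^a)\otimes\Xi^{-a}\to M_H$ is $(2g+2)$-regular. For every $n$ we therefore have a presentation
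$$
\bigoplus\Xi^{-2a}\to\bigoplus\Xi^{-a}\to\T\to0 .
$$
Together with (\ref{homs}) it gives
\begin{equation}\label{homT}
\Hom(\T\otimes F,\Q)=\Hom(\T\otimes F,N)=\Hom(\T^{\otimes2}\otimes F,N)=0 .
\end{equation}

Regard $Y$ as a localization of $\Y$. The bundle $G_Y$ is pulled back by $p$, so it has a canonical flat connection $\nabla$ along $\T$. Choose connections $\nabla_\mu$ on $F$ along $\T$ over the members of an affine cover of $Y$. The $\O$-linear maps $\nabla_\mu-\nabla_{\mu'}$ and $\nabla f-f\nabla_\mu$ form a \v Cech cocycle with values in the complex $\Q=[F\to G_Y]$. Its class lies in $\Hom(\T\otimes F,\Q)=0$. So the $\nabla_\mu$ can be corrected to a global connection for which $f$ is horizontal. Its curvature takes values in $N$, and vanishes by (\ref{homT}).

\smallskip
{\it Step 3: $F$ descends along $n_P\circ p$.}
Spread out $F$, $f$ and the connection over an open subset of $S$, and choose a general closed point $s$ in it. The map $p$ is smooth and embeds the fiber $Y_s$ in $P$. So the completion of $\Y$ along $Y_s$ is locally the product of a formal polydisc with the completion of $P$ along $Y_s$. Taking horizontal sections descends $F$ and $f$ to the latter completion. By fact \ref{leff} they extend to a neighborhood of $Y_s$ in $P$. Its complement has codimension at least three, so we obtain a reflexive sheaf $F'$ on $P$ with a map $F'\to G_n$.

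On the completion of $\Y$ we have an isomorphism $p^*F'\cong F$ over $G_n$. By Grothendieck's existence theorem it is defined over $\hat\O_{S,s}$, and hence over a field extension of $\K$. Maps $p^*F'\to F$ over $G_Y$ are the solutions of a system of linear equations over $\K$. Over the extension field the solution is unique, since $\Hom(F,N)=0$. So the isomorphism is defined on $Y$.

Let $\zeta\in P[n]$. By step 1 there is now a unique isomorphism $u_\zeta:p^*t_\zeta^*F'\to p^*F'$ on $Y$ over $G_Y$. Its derivative along the fibers of $p$ lies in $\Hom(\T\otimes F,N)=0$. So $u_\zeta$ is the pullback of a rational isomorphism on $P$. The map $Y\to P$ is flat, and its image contains the generic point of every divisor. Thus this rational map is an isomorphism in codimension one, and by reflexivity everywhere. By uniqueness the $u_\zeta$ satisfy the cocycle condition. Therefore $F'$ is a pullback under $n_P$, and $c_1(F')=d_iH$ is an integer multiple of $n^2\Xi=nH$. This contradicts $0<d_i<n$, and proves (\ref{gap}).

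\smallskip
{\it Step 4: conclusion.}
By step 1 and (\ref{gap}) we have $\phi_1-\phi_l\le2a/(\a n)$. Since $\ch_2G=0$, we have $Z_{i\a}(G_Y)=\omega^2(r\a^2/2+i\a)$, whose phase is less than $1/2$ and independent of $n$. So $\phi_1<1/2$ for large $n$. For $m\le-\a n$ the line bundle $H^{-m}$ has class $y\omega$ with $y\ge\a$. It is stable with central charge $\omega^2((\a^2-y^2)/2+i\a y)$, so its phase is at least $1/2$. Hence $\Hom(H^{-m},G_Y)=0$.
\end{proof}

\section{The curve of twisted sections}\label{count}
For a coherent sheaf $F$ on $P$ let $\L_F$ be the $g$-th cohomology sheaf of the Fourier--Mukai transform of the derived dual of $F$, taken with the inverse Poincar\'e bundle. This sheaf on $\hat P$ is contravariant in $F$, and its fiber at $\xi$ is $H^0(F\otimes\xi)^*$.

\begin{fact}[\cite{jp}, section 2]\label{JP}
For all large integers $t$
$$
\chi(\varphi^*\L_F\otimes\Xi^t)=2^h\,t^g\lim_{n\to\infty,\ t\mid n}n^{-2g}\,h^0\big(n_P^*F\otimes\Xi^{n^2/t}\big).
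$$
\end{fact}
In \cite{jp} the limit appears as $t^{-2g}$ times the generic value of $h^0(t_P^*F\otimes\Xi^t\otimes\xi)$. The two agree, since our $h^0$ is the sum of these numbers over $\xi\in\hat P[n/t]$.

The sheaf $L:=\L_E$ is a line bundle. For it fact \ref{JP} gives $\chi(\varphi^*L\otimes\Xi^t)=2^h(t+2)^g$, so $\varphi^*L$ has class $2\Xi$. The inclusion $G\subset E$ makes $\L_G$ a quotient of $L$. Thus $\L_G=L|_\Gamma$ for a symmetric closed subscheme $\Gamma\subset\hat P$.

\begin{prop}\label{hilb}
We have $\chi(L^j|_\Gamma)=2gj+1-g-h$. In particular $\Gamma$ has dimension one.
\end{prop}
\begin{proof}
Fix a large $t$ and $0<\a<1/t$. Let $n$ be a multiple of $2t$, large in terms of $\a$, and put $d:=H^g$. The implied constants below do not depend on $\a$ or $n$.

Cutting by general divisors of $|H|$, we get smooth varieties $P=Y_g\supset\dots\supset Y_3\supset Y_2$, with $\dim Y_j=j$ and $K_{Y_j}=H^{g-j}$. The restrictions of $G_n$ to them are reflexive \cite[section 1.1]{hl}. By proposition \ref{chern} the threefold $Y_3$ avoids $n_P^{-1}(B)$, so on it we have
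\begin{equation}\label{lagn}
0\to G_n^\vee\to\O^{2r}\to G_n\to0 .
\end{equation}
Put $h^i_j(m):=h^i(Y_j,G_n\otimes H^m)$ and $e_j:=h^0_j-h^1_j$. By reflexivity $h^0_j(m)=h^1_j(m)=0$ for $m\ll0$. The first six terms of the cohomology sequence of restriction to $Y_{j-1}$ give $e_j(m)-e_j(m-1)\ge e_{j-1}(m)$, and the opposite inequality for $h^0$. Hence
\begin{equation}\label{morse}
\sum_{m'\le m}e_{j-1}(m')\ \le\ e_j(m)\ \le\ h^0_j(m)\ \le\ \sum_{m'\le m}h^0_{j-1}(m').
\end{equation}
We will show that $e_3$ and $h^0_3$ nearly agree, so that these bounds determine $h^0_g$.

By proposition \ref{GM} and (\ref{morse}), $h^0_2(m)=h^0_3(m)=0$ for $m\le-\a n$. Let $m\ge m_0:=\lceil\a n\rceil+g$ and $j=2,3$. Then (\ref{lagn}), Kodaira vanishing and Serre duality give
$$
h^j_j(m)=0,\qquad h^{j-1}_j(m)=h^0_j(g-j-m)=0 .
$$
So $h^0_2(m)$ and $e_3(m)$ are Euler characteristics. By Riemann--Roch, for $m_0\le m\le n$
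\begin{equation}\label{RR}
\begin{aligned}
h^0_2(m)&=d\,\big(rm^2/2+nm+O(n)\big),\\
e_3(m)&=d\,\big(rm^3/6+nm^2/2+cn^3/6+O(n^2)\big).
\end{aligned}
\end{equation}
The function $h^0_2$ is non-decreasing, so
$$
h^0_3(m_0)\le\sum_{m\le m_0}h^0_2(m)=O(\a^2n^3d).
$$
Since $c\ge0$, it follows that $h^1_3(m_0)=h^0_3(m_0)-e_3(m_0)=O(\a^2n^3d)$. The restriction sequence also gives
$$
h^1_3(m-1)\le h^1_3(m)+h^0_2(m),\qquad h^1_3(m)\le h^1_3(m-1)+h^1_2(m).
$$
Using the first inequality below $m_0$ and the second above it, we get $h^1_3(m)=O(\a^2n^3d)$ for all $m$.

Moreover $h^1_3(m)=0$ for $m<-rn$. Indeed, on $Y_3$ the bundle $G':=\bigwedge^{r-1}G_n$ is globally generated, and for such $m$ the bundle $G_n^\vee\otimes H^{-m}$ is the product of $G'\otimes\det G'$ with an ample line bundle. So $H^2(K_{Y_3}\otimes G_n^\vee\otimes H^{-m})=0$ by Griffiths' vanishing theorem \cite[section 7.3]{la}.

Thus both $e_3(m)$ and $h^0_3(m)$ vanish for $m<-rn$. For $-rn\le m\le n$ both are equal to
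$$
d\,\big(rm_+^3/6+nm_+^2/2+O(\a^2n^3)\big),\qquad m_+:=\max(m,0).
$$
Here the upper bound comes from summing $h^0_2$. The lower bound comes from (\ref{RR}) for $m\ge m_0$, and from the bound on $h^1_3$ for $m<m_0$. Applying (\ref{morse}) $g-3$ times, we obtain
$$
h^0_g(n/t)=dn^g\left(\frac{r\,t^{-g}}{g!}+\frac{t^{1-g}}{(g-1)!}+O(\a^2)\right).
$$
We have $dn^g=2^hg!\,n^{2g}$. Letting $n\to\infty$ and then $\a\to0$, fact \ref{JP} gives $\chi(\varphi^*\L_G\otimes\Xi^t)=4^h(r+gt)$. It remains to put $t=2j-2$, divide by $\deg\varphi=4^h$, and use $r=g-h+1$.
\end{proof}

\section{Characterizing Pryms by vanishing theta constants}
\begin{thm}\label{main}
Let $k\ge3$ and $h\ge0$, and let $(P,\Xi)\in\A$ be Hodge general. The following are equivalent:
\begin{itemize}
\item[(a)] $P$ has a period matrix satisfying (\ref{van});
\item[(b)] $(P,\Xi)$ is the Prym variety of a smooth or nodal cover with $2k+2$ smooth ramification points, whose base has arithmetic genus $h$;
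\item[(c)] $(P,\Xi)$ lies in $\PP$.
\end{itemize}
\end{thm}
\begin{proof}
We noted in section 1 that (b) implies (c). Since $\ZZ$ is closed, (c) implies (a) by theorem \ref{local}. Assume (a). The use of the Torelli theorem below follows Welters' treatment of curves of twice the minimal class \cite{we}.

Let $u:\tC\to\hat P$ be the normalization of any integral curve in $\hat P$. The map $u^*:P\to J(\tC)$ pulls the theta divisor back to $\mu\Xi$ for an integer $\mu\ge1$. This says that the homology class of the curve, viewed as an alternating form on $H^1(\hat P,\Z)=\Lambda$, is $\mu\Xi$. Since $\varphi^*L$ has class $2\Xi$, we get $\deg u^*L=2g\mu$. By proposition \ref{hilb} the fundamental cycle of $\Gamma$ is therefore a single integral curve $\Gamma_0$, with multiplicity one and with $\mu=1$. The kernel of $\O_\Gamma\to\O_{\Gamma_0}$ has finite length, so
\begin{equation}\label{pa}
p_a(\Gamma_0)\ge g+h .
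\end{equation}
From now on $\tC$ is the normalization of $\Gamma_0$.

\smallskip
{\it The involution.} Since $\mu=1$, the map $u^*$ embeds $\Lambda$ isometrically in $H_1(\tC,\Z)$. Let ${\rm pr}$ be the orthogonal projection to $V:=\Lambda\otimes\R$. Up to sign and translation, $u$ is the Abel--Jacobi map followed by ${\rm pr}:J(\tC)\to V/\Lambda^\vee=\hat P$. Because $2\Lambda^\vee\subset\Lambda$, the reflection $1-2\,{\rm pr}$ is integral. It is thus an automorphism of the polarized Jacobian.

We claim that it is induced by an involution $\iota$ of $\tC$. If $V=H_1(\tC,\R)$, we take the involution coming from $\Gamma_0=-\Gamma_0$. Otherwise, by the Torelli theorem one of $\pm(1-2\,{\rm pr})$ is induced by an involution $\iota$. With the minus sign, the image $P'$ of $P$ in $J(\tC)$ would be the image of $J(\tC/\iota)$, and its induced polarization would have Euler characteristic at least $2^{g-1}$. But this number divides $\chi(\Xi)=2^h$. The claim follows.

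So $P'$ is the Prym variety of $\tC\to C:=\tC/\iota$, with lattice $\Lambda':=H_1(\tC,\Z)^-\supset\Lambda$. The cover is ramified, since otherwise the Euler characteristic on $P'$ would be $2^g$. This Euler characteristic is then $2^{g(C)}$. Thus for some $\nu\ge0$ we have
$$
[\Lambda':\Lambda]=2^\nu,\qquad g(C)=h-\nu,\qquad g(\tC)=g+h-\nu,
$$
and there are $2(r+\nu)\ge8$ ramification points $p_i$. We use the notations $D$ and $c_{ij}\in\Lambda'$ of section \ref{prym} for this cover.

\smallskip
{\it The singularities of $\Gamma_0$.} The differential of $u$ is given by the anti-invariant forms $H^0(K_CD)$. The bundle $K_CD$ has degree at least $2g(C)+2$, so it is very ample. Hence $u$ is an immersion, and its tangent directions at different ramification points are different.

Suppose that $u(q)=u(q')$ with $q\ne q'$. The composition of $u$ with the doubling map $V/\Lambda^\vee\to V/\Lambda'$ is $q\mapsto q-\iota q$, up to sign and translation. So $q+\iota q'\sim q'+\iota q$. If these two divisors were different, $\tC$ would be hyperelliptic. Then $\iota$, having more than four fixed points, would be the hyperelliptic involution, and this would force $q=q'$. So the divisors are equal, and $q,q'$ are ramification points.

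We have $u(p_j)-u(p_i)=\pm c_{ij}/2$, so $p_i$ and $p_j$ are identified exactly when $c_{ij}\in2\Lambda^\vee$. The form is even on $2\Lambda^\vee$, so by (\ref{cij}) no three points are identified. Thus $\Gamma_0$ has only nodes, obtained by gluing disjoint pairs of ramification points. By (\ref{pa}) there are at least $\nu$ of them.

\smallskip
{\it The lattice.} For each glued pair, the functional $\langle\,\cdot\,,c_{ij}\rangle$ modulo 2 on $\Lambda'$ vanishes on $\Lambda$. Any $\nu+1$ or fewer of these functionals are independent. To see this, choose a ramification point $p_0$ outside the pairs, and evaluate on the cycles $c_{0i}$ using (\ref{cij}). Since $[\Lambda':\Lambda]=2^\nu$, there are exactly $\nu$ nodes, and
\begin{equation}\label{lat}
\Lambda=\{\lambda\in\Lambda':\ \langle\lambda,c_{ij}\rangle\text{ is even for all glued pairs}\}.
\end{equation}
So $(\Gamma_0,\iota)$ is a nodal cover with $2r$ smooth fixed points, and its quotient has arithmetic genus $h$.

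Its Prym variety has lattice $H^1(\Gamma_0,\Z)^-$. This lattice embeds in $H^1(\tC,\Z)^-=\Lambda'$, because $\iota$ acts trivially on the dual graph. It contains $\Lambda=H^1(\hat P,\Z)$, because $\iota$ is induced by a map $y\mapsto{\rm const}-y$ of $\hat P$. Conversely, a path $a$ joining a glued pair is closed in $\Gamma_0$, so an anti-invariant class takes an even value on $c_{ij}=a-\iota a$. By (\ref{lat}) we get $H^1(\Gamma_0,\Z)^-=\Lambda$. Thus the restriction map $P=\Pic^0(\hat P)\to\Pic^0(\Gamma_0)$ is an isomorphism onto the Prym variety, and it respects the polarizations since $\mu=1$.
\end{proof}

\begin{cor}
The Prym locus $\PP$ is an irreducible component of $\ZZ$. It is the only component that contains a Hodge general abelian variety.
\end{cor}
\begin{proof}
If a component has one Hodge general point, then its very general point is Hodge general, so the component lies in $\PP$ by theorem \ref{main}. On the other hand $\PP\subset\ZZ$, and the very general point of $\PP$ is Hodge general by \cite{bp}.
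\end{proof}

We spell out the case with the fewest equations.

\smallskip
\noindent{\bf Eight branch points:} For $k=3$ the only even characteristic in (\ref{van}) is $\kappa$, and all even characteristics are equivalent under a change of basis. So, outside the Hodge loci, the $(3g-4)$-dimensional Prym locus is defined by the $2^{g-3}$ equations
$$
\tch{000\ \ 0}{000\ \ \rho}(\tau,0)=0,\qquad\rho\in\F_2^{g-3}.
$$
In dimension 3 this is the classical hyperelliptic theta-null. In dimension 4 two theta-nulls describe the Pryms of bielliptic curves of genus 5. In dimension 6 there are eight equations for a locus of codimension seven, and from there on the system is overdetermined.

There is also a projective formulation. The $x_\s$ are a basis of sections of the dual polarization on $\C^g/2\Lambda^\vee\cong\hat P$. The space of quadratic relations among them is invariant under the operators $\gamma_m$, so it is spanned by some of the $Q_m$. By (\ref{bil}) we get

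\begin{cor}
The image in $\P^7$ of a Hodge general abelian variety of type $(1,\ldots,1,2,2,2)$ under its complete linear system lies on a quadric if and only if the dual abelian variety is the Prym variety of a smooth or nodal cover with eight smooth ramification points.
\end{cor}

{\bf Final remark.} Some hypothesis on $P$ is necessary in theorem \ref{main}. A block diagonal period matrix, with a suitably marked hyperelliptic block of size $k$ and an arbitrary block of size $h$, satisfies (\ref{van}). These matrices depend on $2k-1+h(h+1)/2$ parameters, which exceeds $\dim\PP$ for $h\ge6$. We have not classified the additional components of $\ZZ$, and we do not know whether they can contain simple abelian varieties outside $\PP$.

\end{document}
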